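\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\Sm}{\mathcal S}
\newcommand{\En}{\mathcal E}
\newcommand{\DD}{\mathsf D}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The Edwards--Wilkinson limit and the Einstein relation for a random string in a periodic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the stochastic heat equation on the line with a periodic potential of arbitrary strength, for instance the overdamped sine-Gordon equation. Under diffusive scaling, and from general initial data, its solution converges to a linear stochastic heat equation whose mobility is given by a variational formula. The same mobility governs the asymptotic velocity of the infinite string under a small constant force. For the sine-Gordon equation it obeys an Arrhenius law with the energy of a single kink. The proofs rest on a resolvent equation and use no spectral gap estimate.
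\end{abstract}

We determine the diffusive scaling limit and the linear response of an elastic string in a periodic potential,
\begin{equation}\label{eq}
\partial_tu=\partial_x^2u-V'(u)+F+\sqrt2\,\xi,\qquad t>0,\ x\in\R .
\end{equation}
Here $\xi$ is a space-time white noise, $F$ is a constant force, and $V$ is any $C^2$ function of period one. To each slope $\rho\in\R$ we attach a static variance $\sigma^2>0$ and a mobility $\mu\in(0,1]$, defined in \eqref{chi} and \eqref{mu}, and we put $\kappa=\mu/\sigma^2$. There are three results.
\begin{enumerate}
\item If $F=aN^{-3/2}$ and the rescaled initial data converge, with a uniform linear growth bound, then $N^{-1/2}(u(N^2t,Ny)-\rho Ny)$ converges in law to the solution of the Edwards--Wilkinson equation
\[
\partial_th=\kappa\,\partial_y^2h+\mu a+\sqrt{2\mu}\,\zeta ,
\]
where $\zeta$ is a white noise (Theorem \ref{TEW}).
\item For a straight initial string of slope $\rho$, the Einstein relation holds with the long time limit taken first (Theorem \ref{TE}):
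\[
\lim_{F\to0}\ \limsup_{t\to\infty}\Big|\frac{u(t,0)}{Ft}-\mu\Big|=0 .
\]
\item For the sine-Gordon equation at slope $0$ and temperature $\epsilon$, we have $\epsilon\log\mu\to-8$ as $\epsilon\to0$ (Theorem \ref{TA}). The number $8$ is the energy of one kink, which is half the energy of a separated kink--antikink pair.
\end{enumerate}

Equation \eqref{eq} is a classical model for dislocation lines and growing interfaces, and these statements have long been expected. The kink theory of B\"uttiker and Landauer \cite{BL} predicts a velocity which is linear in a small force and proportional to the density of kinks. Spohn \cite{S} proposed, for general stochastic interfaces, that a mobility of Green--Kubo type governs the motion on large scales. To our knowledge none of the three statements has been proved for a non-constant $V$. The closest result is due to Xu \cite{X}, who proved an invariance principle as $t\to\infty$ for a string of fixed length, where the spatial fluctuations disappear in the limit. Hairer and Shen \cite{HS} treat the two-dimensional sine-Gordon equation, and interface models whose periodic potential is sent to zero with the scale.

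The difficulty is that the rescaled reaction term has size $N^{3/2}$, is not a spatial derivative, and comes from a potential which is neither convex nor small. In the language of particle systems the model is non-gradient. The usual treatment of such models is Varadhan's method \cite{V}, which Lu \cite{L} applied to the equilibrium fluctuations of a lattice Ginzburg--Landau model. It requires a sharp spectral gap. We replace the gap by two facts: the Gibbs measure is Markov in $x$, and the dynamics almost contracts the uniform norm. The second fact also lets us leave equilibrium.

Several tools are borrowed. Rewriting an observable by means of a resolvent equation and It\^o's formula is the method of Kipnis and Varadhan \cite{KV}. For reaction-diffusion equations it appears in \cite{X} and, as a way to prove pathwise uniqueness, in \cite{CDF}. Localization by conditional expectations comes from \cite{V}, and averaging them over the size of the window from Giunti, Gu and Mourrat \cite{GGM}. Time increments are estimated as by Lyons and Zheng \cite{LZ}. For a single particle, Lebowitz and Rost \cite{LR} treated a force of critical size by Girsanov's theorem, and Gantert, Mathieu and Piatnitski \cite{GMP} passed from there to infinite times by regeneration. We follow the same two stages, with a comparison argument in place of regeneration.

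We do not prove the KPZ behaviour which Krug and Spohn \cite{KS} predict at fixed $F\ne0$, nor the nonlinear hydrodynamic limit. Theorem \ref{TE} bounds the upper and lower velocities, and does not assert that they coincide at fixed $F$.

\subsection{Examples}

\begin{Example}\label{SG}
The overdamped sine-Gordon equation at temperature $\epsilon>0$ is
\[
\partial_t\phi=\partial_x^2\phi-\sin\phi+F+\sqrt{2\epsilon}\,\xi .
\]
With $\ell=4\pi^2/\epsilon$, the function $u(t,x)=\phi(\ell^2t,\ell x)/2\pi$ solves \eqref{eq} with potential $V(z)=(\ell/2\pi)^2(1-\cos2\pi z)$ and force $\ell^2F/2\pi$. The ratio of velocity to force is unchanged. Thus our results cover every temperature.
\end{Example}

\begin{Example}
For $\rho=0$, $F=0$ and $\delta=N^{-1/2}$, the rescaled equation is
\[
\partial_th=\partial_y^2h-\delta^{-3}V'(h/\delta)+\sqrt2\,\xi .
\]
Its solution converges in law as $\delta\to0$. If $V$ is not constant, it does not converge in probability. Indeed $\mu<1$ by Proposition \ref{bounds}, and so the limit \eqref{lim} contains a noise independent of $\xi$.
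\end{Example}

\subsection{Notations}

Let $\Omega=C(\R)/\Z$ be the space of continuous paths modulo integer constants. We identify functions on $\Omega$ with functions on $C(\R)$ such that $f(u+1)=f(u)$. We write $\tau_xu=u(\cdot+x)$, and $\F_{s,r}$ for the $\sigma$-field on $\Omega$ generated by the restriction to $[s,r]$.

A function $f$ on $\Omega$ belongs to $\Sm$ if it is bounded, depends only on the restriction of $u$ to some compact interval $I$, and is continuously Fr\'echet differentiable on $C(I)$, with derivative
\[
k\mapsto\int_I D_xf(u)\,k(x)\,dx ,
\]
where $D_xf(u)$ is bounded and measurable in $(x,u)$. We set $D_xf=0$ for $x\notin I$.

For a random variable $X$, $\|X\|_p$ is the $L^p$ norm and $\|X\|_*=\sup_{p\ge1}p^{-1/2}\|X\|_p$ is the sub-Gaussian norm. The scale $N\ge1$ is a real number. Positive constants $c,C$ may change from line to line and never depend on $N$.

\section{The Gibbs measures}

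The following assumption is in force throughout.

\begin{Hypothesis}
The function $V:\R\to\R$ is of class $C^2$ and has period one.
\end{Hypothesis}

For $\theta\in\R$, the operator $\frac12(\frac d{dz}+\theta)^2-V$ on the circle has a simple principal eigenvalue $\gamma(\theta)$ with a positive eigenfunction. Let $\psi$ be this eigenfunction multiplied by $e^{\theta z}$, and let $b=\psi'/\psi$. Then $b$ is periodic and
\begin{equation}\label{ric}
\tfrac12(b'+b^2)=V+\gamma,\qquad \int_0^1b\,dz=\theta .
\end{equation}
We denote by $\nu$ the law on $\Omega$ of the solution of
\begin{equation}\label{sde}
du(x)=b(u(x))\,dx+dB(x),\qquad x\in\R,
\end{equation}
which is stationary modulo one. It is invariant and ergodic under the shifts $\tau_x$. The reversed path $x\mapsto u(-x)$ solves an equation of the same form, with $-\theta$ in place of $\theta$. Expectations and norms of functions on $\Omega$ refer to $\nu$.

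By the formulas of Girsanov and It\^o, the law of $u|_{[s,r]}$ given $u(s)$ has density
\begin{equation}\label{dens}
\frac{\psi(u(r))}{\psi(u(s))}\exp\Big(-\int_s^r\big(V(u)+\gamma\big)\,dx\Big)
\end{equation}
with respect to Wiener measure. Hence, given the path outside a bounded interval, the path inside is a Brownian bridge weighted by $\exp(-\int V(u)\,dx)$.

The mean slope is $\rho=\E\,b(u(0))=\gamma'(\theta)$. The function $\gamma$ is analytic, and by the Feynman--Kac formula it is convex and equal to $\theta^2/2+O(1)$. So $\theta\mapsto\rho$ is a bijection of $\R$. From now on $\rho$ is fixed.

By the Fredholm alternative there is a function $\chi$, with $\chi(z)-z$ periodic, which solves the first of the equations
\begin{equation}\label{chi}
\tfrac12\chi''+b\chi'=\rho,\qquad \sigma^2:=\E\,\chi'(u(0))^2 .
\end{equation}
We have $\chi'>0$. Indeed, $\chi'$ is periodic with mean one. If $\rho\neq0$, its derivative would have the same sign at all its zeros, so there are none. If $\rho=0$, it solves a homogeneous first order equation.

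To a path $u$ we associate the rescaled path $h_N(y)=N^{-1/2}(u(Ny)-\rho Ny)$.

\begin{Lemma}\label{static}
\begin{enumerate}
\item Under $\nu$, $h_N-h_N(0)$ converges in law to $\sigma$ times a two-sided Brownian motion, and $\|h_N(y)-h_N(y')\|_*\le C|y-y'|^{1/2}$.
\item Let $R\geq1$ and let $p$ be $K$-Lipschitz. There is a probability $\nu'$ with $\|d\nu'/d\nu\|_2\le e^{CK^2R}$ such that
\[
\nu'\big(\osc_{[-2R,2R]}(h_N-p)\le C\sqrt R\,\big)\ge\tfrac12 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $\chi(z)-z$ is bounded, and $d(\chi(u(x))-\rho x)=\chi'(u(x))\,dB(x)$. The martingale central limit theorem gives the convergence. The same identity gives the bound when $N|y-y'|\ge1$, and \eqref{sde} gives it otherwise.

For the second statement, add the drift $N^{-1/2}p'(x/N)/\chi'(u(x))$ to \eqref{sde} on $[-2RN,2RN]$. The integral of its square is at most $CK^2R$, which bounds the density. Under the new law, the increments of $\chi(u(x))-\rho x-\sqrt N\,p(x/N)$ on this interval form a martingale with variance at most $CRN$. We conclude by Doob's inequality.
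\end{proof}

We shall use the ergodic theorem in the following form. If $\eta\in L^1(\nu)$ and $\varphi\in C([0,1])$, then
\begin{equation}\label{erg}
\int_0^1\varphi(y)\,\eta(\tau_{Ny}u)\,dy\longrightarrow\E\,\eta\int_0^1\varphi\,dy\qquad\text{in }L^1(\nu).
\end{equation}

\section{The equation and its generator}

Let $I$ be $\R$ or a bounded open interval, and let $u_0$ be continuous with at most linear growth. The \emph{solution in $I$ with datum $u_0$} is the continuous mild solution of \eqref{eq} in $I$ which equals $u_0$ at time $0$, and outside $I$ at all times. It exists and is unique because $V'$ is bounded and Lipschitz. On bounded time intervals it differs from the solution of the linear equation by a bounded function, so almost surely it grows at most linearly in $x$.

For $F=aN^{-3/2}$, the function $h_N(t,y)=N^{-1/2}(u(N^2t,Ny)-\rho Ny)$ solves
\begin{equation}\label{resc}
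\partial_th_N=\partial_y^2h_N-N^{3/2}V'(\sqrt N\,h_N+\rho Ny)+a+\sqrt2\,\xi .
\end{equation}
The rescaled noise is again a white noise, and we keep the name $\xi$ for it.

\begin{Lemma}\label{comp}
Let $h,\tilde h$ be continuous, of at most linear growth, and solve \eqref{resc} in $(t_0,t_1)\times I$ with the same $a$ and $\xi$. If $h\le\tilde h+m$ on the parabolic boundary, where $m\in\R$ may be random, then $h\le\tilde h+m+N^{-1/2}$ in the whole region. If $m\in N^{-1/2}\Z$, the term $N^{-1/2}$ may be dropped.
\end{Lemma}

\begin{proof}
Round $m$ up to $m'\in N^{-1/2}\Z$. By periodicity, $\tilde h+m'$ is a solution. The difference $h-\tilde h-m'$ solves, path by path, a linear heat equation with a bounded potential and no noise. The maximum principle applies.
\end{proof}

In the rest of this section $F=0$ and $I$ is bounded. For fixed boundary values the weighted Brownian bridge is reversible for \eqref{eq}; see \cite{F} and \cite[Chapter 12]{DZ}. Hence the solution in $I$, with a datum of law $\nu$ independent of $\xi$, is a stationary reversible process in $\Omega$. We call it the \emph{stationary solution in $I$}.

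\begin{Lemma}\label{incr}
Uniformly in $N$ and $I$, the rescaled stationary solution satisfies
\[
\|h_N(t,y)-h_N(s,y')\|_*\le C\big(|t-s|^{1/4}+|y-y'|^{1/2}\big).
\]
\end{Lemma}

\begin{proof}
Spatial increments are covered by Lemma \ref{static}. Let $k$ be smooth with compact support in the rescaled interval. Let $A=\int(h_N(t,y)-h_N(s,y))k(y)\,dy$, and let $A'$ be the integral over $[s,t]$ of the drift in \eqref{resc} tested against $k$. Then $A-A'$ is a centred Gaussian variable with variance $2|t-s|\int k^2$. By reversibility, $(-A,A')$ has the law of $(A,A')$, so $A+A'$ has the same Gaussian law. Therefore $\|A\|_*^2\le C|t-s|\int k^2$.

This extends to bounded $k$ with compact support, by approximation and because nothing moves outside the interval. Taking $k=\delta^{-1}1_{[y,y+\delta]}$, we get
\[
\|h_N(t,y)-h_N(s,y)\|_*\le C\big(\delta^{1/2}+|t-s|^{1/2}\delta^{-1/2}\big),
\]
and we choose $\delta=|t-s|^{1/2}$.
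\end{proof}

Now let $I=(0,N)$ and $e_k(y)=\sqrt2\sin\pi ky$. We define
\[
Y_k=\int_0^1\big(h_N(y)-(1-y)h_N(0)-yh_N(1)\big)\,e_k(y)\,dy .
\]
Let $\mathcal C$ be the linear span of the smooth compactly supported functions of $u(0)$ modulo one, $u(N)-u(0)$, and finitely many $Y_k$. The Fr\'echet derivative of $g\in\mathcal C$ on $C([0,N])$ consists of bounded atoms at $0$ and $N$, and a bounded density $D_xg$. Denote by $\bar u$ the affine interpolation of the boundary values. With the trace and scalar product of $L^2(0,N)$, the generator is
\[
Lg=\operatorname{Tr}D^2g+\langle u-\bar u,\partial_x^2Dg\rangle-\langle V'(u),Dg\rangle,\qquad g\in\mathcal C .
\]

This operator is symmetric, and its closure in $L^2(\F_{0,N},\nu)$ is self-adjoint. To see this, note that for fixed $N$ the measure $\nu$ has a density, bounded above and below, with respect to the product of the law of the boundary values and a Brownian bridge. For that product the first two terms form a diagonal Ornstein--Uhlenbeck operator with core $\mathcal C$. The last term is a perturbation of relative bound zero. So $\lambda-L$ has dense range for large $\lambda$.

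We write $D(L)$ for the domain of the closure; it contains the $Y_k$. The gradient $D$ extends to $D(L)$, and so does It\^o's formula along the stationary solution. Gaussian integration by parts for $g\in\mathcal C$, followed by closure, gives
\begin{equation}\label{ibp}
-N^2\,\E[f\,Lg]=\E\int_0^1\DD_yf\;\DD_yg\,dy,\qquad \DD_y:=N^{3/2}D_{Ny},
\end{equation}
for $g\in D(L)$ and $f\in D(L)+\Sm$. We put $[g]_N^2=\E\int_0^1(\DD_yg)^2dy$. Note that $\DD_yY_k=e_k(y)$.

\section{The cell problem}

For $f\in\Sm$ we define
\[
\nabla f(u)=\int_\R(D_zf)(\tau_{-z}u)\,dz .
\]
Thus $\nabla f(\tau_xu)$ is the derivative at $x$ of the formal integral $\int f(\tau_zu)\,dz$.

\begin{Definition}
The mobility at slope $\rho$ is
\begin{equation}\label{mu}
\mu=\inf_{f\in\Sm}\E\,(1+\nabla f)^2 .
\end{equation}
We denote by $\omega$ the projection of $1$ on the orthogonal complement of $\nabla\Sm$ in $L^2(\nu)$, and we put $\omega_x=\omega\circ\tau_x$.
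\end{Definition}

The function $\omega$ is an $L^2$ limit of functions $1+\nabla f$. By orthogonality and stationarity,
\begin{equation}\label{orth}
\E\,\omega=\E\,\omega^2=\mu,\qquad \int_\R\E[\omega_x\,D_xf]\,dx=0,\quad f\in\Sm .
\end{equation}

\begin{Proposition}\label{bounds}
We have $e^{-4\osc b}\le\mu\le1$. Moreover, $\mu<1$ unless $V$ is constant, and $\mu\to1$ as $|\rho|\to\infty$.
\end{Proposition}

\begin{proof}
{\it Step 1. Moving a kink through the string.} Let $H$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\ell,\infty)$. For $f\in\Sm$, the function $s\mapsto f(u+H(\cdot-s))$ equals $f(u)$ for large $|s|$, so its derivative integrates to zero. Taking expectations and using stationarity,
\[
0=\iint\E\big[(D_zf)(u+H(\cdot-s))\big]H'(z-s)\,dz\,ds=\int H'(x)\,\E\big[\nabla f(\tau_x(u+H))\big]\,dx .
\]
The path $v=u+H$ solves \eqref{sde} with the extra drift $b(v-H)-b(v)+H'$. This drift vanishes outside $[0,\ell]$ and is bounded by $\beta+H'$, where $\beta=\osc b$. So the law of $v$ has a density $\mathcal R_H$ with respect to $\nu$, and
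\[
\E\,\mathcal R_H^2\le\exp\Big(\beta^2\ell+2\beta+\int(H')^2dx\Big).
\]
It follows that $1=\int H'(x)\,\E[\mathcal R_H\,(1+\nabla f)\circ\tau_x]\,dx\le\|\mathcal R_H\|_2\|1+\nabla f\|_2$, that is,
\begin{equation}\label{kink}
\mu\ge1/\E\,\mathcal R_H^2 .
\end{equation}
We let $\int(H')^2$ tend to $1/\ell$ and optimize in $\ell$. This gives $\mu\ge e^{-4\beta}$.

\medskip
{\it Step 2.} The choice $f=0$ gives $\mu\le1$. If $\mu=1$, then $\omega=1$. In that case \eqref{orth}, applied to $f(\cdot+m)$, shows that $\E f(u+m)$ does not depend on $m\in\R$. The class $\Sm$ determines $\nu$, since it contains the real and imaginary parts of $\exp(i\int uk)$ for $k\in C_c(\R)$ with $\int k\in2\pi\Z$. Hence $\nu$ is invariant under all vertical shifts. So $b$ is constant, and so is $V$.

\medskip
{\it Step 3.} Let $\theta^2>2\osc V$. Integrating \eqref{ric}, we find $V+\gamma\ge\theta^2/2-\osc V>0$. Thus $b'>0$ at any zero of $b$, and by periodicity $b$ has no zeros. At its maximum and its minimum, $b^2=2(V+\gamma)$. Therefore $\osc b\le2\osc V/|\theta|$, which tends to zero as $|\theta|\to\infty$.
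\end{proof}

The next lemma is the main estimate. It localizes the orthogonality relation in \eqref{orth} to a macroscopic window, at a cost which involves the $L^2$ norm and only a vanishing multiple of the energy.

\begin{Lemma}\label{cut}
Let $\varphi\in C^1([0,1])$ vanish at $0$ and $1$, and put
\[
\Lambda_N(g)=\E\int_0^1\varphi(y)\,\omega_{Ny}\,\DD_yg\,dy .
\]
There are numbers $\delta_N\to0$ such that
\[
|\Lambda_N(g)|\le4\|\varphi'\|_\infty\big(\|g\|_2+\delta_N[g]_N\big),\qquad g\in D(L).
\]
\end{Lemma}

\begin{proof}
By closure we may assume $g\in\mathcal C$.

\medskip
{\it Step 1. Conditioning on a window.} For $0<s<r\leq N$ let $g_{s,r}=\E[g\,|\,\F_{s,r}]$. By the Markov property, $g_{s,r}(u)$ is computed as follows. Continue $u|_{[s,r]}$ to the right by \eqref{sde}, started at $u(r)$. Continue it independently to the left by the reversed equation, started at $u(s)$. Then average $g$.

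Both continuations are $C^1$ functions of their starting points, with derivatives bounded on $[0,N]$. So $g_{s,r}$ is $C^1$ on $C([s,r])$. For $r<N$ its derivative is the measure
\[
1_{(s,r)}(x)\,\E[D_xg\,|\,\F_{s,r}]\,dx+Z^-_{s,r}\,\delta_s+Z^+_{s,r}\,\delta_r ,
\]
where $Z^\pm_{s,r}$ are the derivatives in the two starting points. They are bounded for fixed $g$ and $N$. Explicitly, if $g'(dx)$ is the Fr\'echet derivative of $g$,
\[
Z^+_{s,r}=\E\Big[\int_{[r,N]}\exp\Big(\int_r^xb'(u(z))\,dz\Big)g'(dx)\,\Big|\,\F_{s,r}\Big].
\]
Given $u(s)$, the variable $g_{s,N}$ is a $C^1$ functional of the increments of $B$ with bounded derivative. Clark's formula \cite{C} says that its martingale integrand is the conditional expectation of its Malliavin derivative, and this is $Z^+_{s,r}$. Thus
\[
g_{s,N}=\E[g\,|\,\F_{s,s}]+\int_s^NZ^+_{s,r}\,dB(r).
\]
The same argument applies to the reversed path, and we obtain
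\begin{equation}\label{atoms}
\int_s^N\|Z^+_{s,r}\|_2^2\,dr\le\|g\|_2^2,\qquad\int_0^r\|Z^-_{s,r}\|_2^2\,ds\le\|g\|_2^2 .
\end{equation}

\medskip
{\it Step 2. Averaging over the window.} Put
\[
w(s,r)=N^{-2}\big(\varphi'(s/N)-\varphi'(r/N)\big),\qquad f=\iint_{0<s<r<N}w(s,r)\,g_{s,r}\,ds\,dr .
\]
Then $|w|\le MN^{-2}$ with $M=2\|\varphi'\|_\infty$. Since $\varphi(0)=\varphi(1)=0$,
\begin{equation}\label{w}
\int_0^x\!\int_x^Nw(s,r)\,dr\,ds=\varphi(x/N).
\end{equation}
The averaging turns the atoms into densities. So $f\in\Sm$, and for $0<x<N$
\[
D_xf=\int_0^x\!\int_x^Nw\,\E[D_xg\,|\,\F_{s,r}]\,dr\,ds+\int_x^Nw(x,r)Z^-_{x,r}\,dr+\int_0^xw(s,x)Z^+_{s,x}\,ds .
\]

\medskip
{\it Step 3. Conclusion.} We insert this expression in \eqref{orth}. By \eqref{atoms} and $\|\omega\|_2\le1$, each of the last two terms contributes at most $MN^{-1/2}\|g\|_2$.

In the first term we move the conditional expectation onto $\omega_x$. Let
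\[
\eta(l)=\|\omega-\E[\omega\,|\,\F_{-l,l}]\|_2,\qquad\delta_N=\frac1N\int_0^N\eta(l)\,dl .
\]
Then $\delta_N\to0$ by martingale convergence, and
\[
\|\omega_x-\E[\omega_x\,|\,\F_{s,r}]\|_2\le\eta(x-s)+\eta(r-x).
\]
By \eqref{w}, the first term therefore contributes $N^{-1/2}\Lambda_N(g)$, up to an error at most
\[
2M\delta_N\int_0^N\|D_xg\|_2\,dx\le2M\delta_NN^{-1/2}[g]_N .
\]
The three contributions add up to zero, and the lemma follows.
\end{proof}

\section{The resolvent equation}

The drift $N^2LY_k$ contains the large reaction term. We now replace $Y_k$ by a nearby function whose drift and gradient can be identified. Let $\alpha_k=\kappa\pi^2k^2$.

\begin{Proposition}\label{res}
For $k\ge1$, let $G_k=(1+\alpha_k)(1-N^2L)^{-1}Y_k$. As $N\to\infty$,
\begin{equation}\label{res1}
\|G_k-Y_k\|_2\to0,\qquad\|N^2LG_k+\alpha_kY_k\|_2\to0,
\end{equation}
and
\begin{equation}\label{res2}
\E\int_0^1\big(\DD_yG_k-e_k(y)\,\omega_{Ny}\big)^2dy\to0 .
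\end{equation}
\end{Proposition}

\begin{proof}
Fix $\lambda>0$ and let $g=(\lambda-N^2L)^{-1}Y_k$. By Lemma \ref{static},
\[
\E\,Y_k^2\to v:=\frac{\sigma^2}{\pi^2k^2},\qquad\alpha_kv=\mu .
\]
The identity $\lambda\|g\|_2^2+[g]_N^2=\E[gY_k]$ shows that $\|g\|_2$ and $[g]_N$ are bounded in $N$. We use $\Lambda_N$ with $\varphi=e_k$.

\medskip
{\it Step 1.} We claim that
\begin{equation}\label{s1}
\lambda\,\E[gY_k]+\Lambda_N(g)\to v .
\end{equation}
For $f\in\Sm$, consider the test function
\[
Y^f=Y_k+N^{-3/2}\int_0^Ne_k(x/N)\,f(\tau_xu)\,dx .
\]
The extension of $e_k$ by zero is Lipschitz. So, uniformly in $u$ and $y$,
\[
Y^f=Y_k+O(N^{-1/2}),\qquad\DD_yY^f=e_k(y)\,(1+\nabla f)(\tau_{Ny}u)+O(N^{-1}),
\]
with constants depending on $f$. We test the equation for $g$ against $Y^f$ and use \eqref{ibp}. This gives
\[
\limsup_{N\to\infty}\big|\lambda\,\E[gY_k]+\Lambda_N(g)-v\big|\le C\|1+\nabla f-\omega\|_2 ,
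\]
with $C$ independent of $f$. The right side can be made arbitrarily small.

\medskip
{\it Step 2.} We claim that
\begin{equation}\label{s2}
\Lambda_N(g)-\alpha_k\,\E[gY_k]\to0 .
\end{equation}
It suffices to prove this along a subsequence of any given sequence of scales. Choose the representative with $u(0)\in[0,1)$. Then $h_N$ converges in law in $C([0,1])$ to $\sigma B$, where $B$ is a Brownian motion started at $0$, and $\|h_N\|_\infty$ has bounded moments of all orders.

We have $g=\hat g_N(h_N)$, where $\hat g_N(h)$ is the integral against $e^{-\lambda t}dt$ of the mean of $Y_k$ at time $t$, for the solution of \eqref{resc} in $(0,1)$ with $a=0$ and datum $h$. Lemma \ref{comp} gives
\[
|\hat g_N(h)-\hat g_N(h')|\le2\lambda^{-1}\big(\|h-h'\|_\infty+N^{-1/2}\big),\qquad h,h'\in C([0,1]).
\]
In particular $\hat g_N(0)$ is bounded, because $\|g\|_2$ is. By a diagonal argument, along a subsequence $\hat g_N$ converges uniformly on compact sets to a Lipschitz function $\hat g$. Tightness and the moment bounds give $\|g-\hat g(h_N)\|_2\to0$.

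For $h=\sigma B$, the variables $h(1)-h(0),Y_1,Y_2,\dots$ are independent centred Gaussians which determine the path. Given $\delta>0$, choose a smooth compactly supported function $\Psi$ of finitely many of them, with $\|\hat g(\sigma B)-\Psi(\sigma B)\|_2<\delta$. Then $\Psi(h_N)\in\mathcal C$, the energy $[\Psi(h_N)]_N$ is bounded, and $\limsup\|g-\Psi(h_N)\|_2\le\delta$. By Lemma \ref{cut}, replacing $g$ by $\Psi(h_N)$ changes the left side of \eqref{s2} by at most $C\delta+o(1)$, with $C$ independent of $\Psi$.

Finally, let $\partial_j$ be the derivative in $Y_j$. By \eqref{erg} and Gaussian integration by parts,
\begin{align*}
\Lambda_N(\Psi(h_N))&=\sum_j\E\Big[\partial_j\Psi(h_N)\int_0^1e_je_k\,\omega_{Ny}\,dy\Big]\\
&\longrightarrow\mu\,\E\,\partial_k\Psi(\sigma B)=\frac\mu v\,\E[(\Psi Y_k)(\sigma B)] .
\end{align*}
This is also the limit of $\alpha_k\E[\Psi(h_N)Y_k]$, which proves \eqref{s2}.

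\medskip
{\it Step 3. Conclusion.} Let $m_N$ be the spectral measure of $-N^2L$ at $Y_k$. Its mass tends to $v$. By \eqref{s1} and \eqref{s2},
\[
\int\frac{m_N(dz)}{\lambda+z}\to\frac v{\lambda+\alpha_k}\qquad\text{for every }\lambda>0 .
\]
So $m_N$ converges weakly to $v\delta_{\alpha_k}$, and
\[
\|G_k-Y_k\|_2^2=\int\Big(\frac{1+\alpha_k}{1+z}-1\Big)^2m_N(dz)\to0 .
\]
Since $N^2LG_k=G_k-(1+\alpha_k)Y_k$, this proves \eqref{res1}. It follows that $[G_k]_N^2\to\alpha_kv=\mu$, and \eqref{s2} gives $\Lambda_N(G_k)\to\mu$. The left side of \eqref{res2} equals $[G_k]_N^2-2\Lambda_N(G_k)+\mu$, so it tends to zero.
\end{proof}

\section{The driven equation}

We fix $a\in\R$ and $T>0$. Let $\xi'$ be a white noise independent of $\xi$. The limit equation is
\begin{equation}\label{lim}
\partial_th=\kappa\,\partial_y^2h+\mu a+\sqrt2\,\big(\mu\,\xi+\sqrt{\mu-\mu^2}\,\xi'\big).
\end{equation}
Its last term is $\sqrt{2\mu}$ times a white noise. In statements about joint laws, $\xi$ is regarded as a random distribution.

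\subsection{Bounded intervals}

\begin{Proposition}\label{dir}
Let $J$ be a bounded open interval. Let $h_N$ solve \eqref{resc} in $J$, with deterministic data $h_N^0$ converging uniformly on $\bar J$ to $h^0$. Let $h$ solve \eqref{lim} in $J$ with datum $h^0$. Then $(h_N,\xi)$ converges in law to $(h,\xi)$, with the topology of $C([0,T]\times\bar J)$ on the first component.
\end{Proposition}

\begin{proof}
Let $J=(y_0,y_0+\ell)$. Replace $u$ by $u(t,x+Ny_0)-\lfloor\rho Ny_0\rfloor$, $N$ by $\ell N$, and $a$ by $\ell^{3/2}a$. Up to a vertical shift smaller than $N^{-1/2}$, this acts on $h_N$ by a translation and a diffusive scaling, which preserve the form of \eqref{lim}. So we may assume $J=(0,1)$.

\medskip
{\it Step 1. The stationary solution.} Let $\bar h_N$ be the rescaled stationary solution, represented so that $|\bar h_N(0,0)-h^0(0)|\le N^{-1/2}$. It is tight by Lemma \ref{incr}. It\^o's formula for $G_k$ and \eqref{res1} give, for each $t$,
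\[
Y_k(t)=Y_k(0)-\alpha_k\int_0^tY_k(s)\,ds+\sqrt2\,M_k(t)+o(1)\quad\text{in }L^2,
\]
where $M_k(t)=\int_0^t\int_0^1\DD_yG_k\;\xi(ds,dy)$. Put $W_k(t)=\int_0^t\int_0^1e_k\,\xi(ds,dy)$. By stationarity, \eqref{res2}, \eqref{erg} and \eqref{orth},
\[
\langle M_j,M_k\rangle_t\to\mu t\,\delta_{jk},\qquad\langle M_j,W_k\rangle_t\to\mu t\,\delta_{jk}\qquad\text{in }L^1 .
\]
By the martingale central limit theorem, $(M_k,W_k)_{k\geq1}$ converges to a family of Brownian motions with these covariances, independent of the limiting initial datum. Thus in the limit $M_k=\mu W_k+\sqrt{\mu-\mu^2}\,W_k'$, with further independent Brownian motions $W'_k$.

Hence every limit point of $\bar h_N$ has constant boundary values, and its sine coefficients solve the equations which characterize \eqref{lim} with $a=0$. So $(\bar h_N,\xi)$ converges to the solution with datum $h^0(0)+\sigma B$, where $B$ is independent of $\xi$ and $\xi'$.

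\medskip
{\it Step 2. Adding the force.} We tilt the probability by
\[
\exp\Big(\frac a{\sqrt2}\int_0^T\!\int_0^1\xi(ds,dy)-\frac{a^2T}4\Big).
\]
Then $\xi-a/\sqrt2$ is a white noise on $(0,T)\times J$, and with this noise $\bar h_N$ solves \eqref{resc} with force $a$. The density is a fixed integrable function of $\xi$, so the joint convergence is preserved. In the limit equation the same change of noise produces the drift $\mu a$. Thus the conclusion of Step 1 holds for every $a$, when the datum has law $\nu$.

\medskip
{\it Step 3. Deterministic data.} Drive $h_N$ and $\bar h_N$ by the same noise and force. Let $A_N=\{\|\bar h_N(0,\cdot)-h^0\|_\infty<\delta\}$, where $\delta>0$ is chosen so that the limiting event has a null boundary. That event has positive probability, by the support property of Wiener measure.

Since $A_N$ is independent of $\xi$, conditioning on it does not change the law of $(h_N,\xi)$. On $A_N$, Lemma \ref{comp} gives $\|h_N-\bar h_N\|_\infty\le\delta+o(1)$. Conditionally on $A_N$, the process $\bar h_N$ converges, jointly with $\xi$, to a solution of \eqref{lim} whose datum is within $\delta$ of $h^0$. By the maximum principle that solution is within $\delta$ of $h$. We let $\delta\to0$.
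\end{proof}

\subsection{An estimate on the whole line}

\begin{Proposition}\label{apr}
Let $h_N$ solve \eqref{resc} in $\R$, with $|h_N(0,y)|\le A(1+|y|)$. Then
\[
\Theta_N:=\sup_{t\le T,\ y\in\R}\frac{|h_N(t,y)|}{1+|y|}
\]
satisfies $\Pro(\Theta_N>z)\le Ce^{-cz^2}$ for $z\ge0$, with constants depending only on $V,\rho,a,T$ and $A$.
\end{Proposition}

\begin{proof}
We bound $h_N$ from above. The lower bound is obtained in the same way, with $-p$ in place of $p$.

\medskip
{\it Step 1. Barriers.} For $R\in\{1,2,4,\dots\}$ and an integer $K\ge0$, let $p(y)=K(|y|-R)_+$. Let $w_{R,K}$ solve \eqref{resc} in $J=(-2R,2R)$ with datum $p$.

Let $\bar h_N$ be the stationary solution in $J$, with zero force, and let $\Delta$ be the supremum of $|\bar h_N(t,y)-\bar h_N(0,y)|$ over $[0,T]\times J$. Lemma \ref{incr} and chaining on intervals of unit length give $\Pro(\Delta>z)\le CRe^{-cz^2}$.

Define a probability $\mathbb Q$ by giving the datum the law $\nu'$ of Lemma \ref{static}, and tilting the noise on $(0,T)\times J$ as in the previous proof. Then $\|d\mathbb Q/d\Pro\|_2\le e^{C(K^2+1)R}$. Under $\mathbb Q$, the process $\bar h_N$ solves \eqref{resc} with force $a$ and a white noise independent of the datum. Realize $w_{R,K}$ with this noise. By Lemma \ref{comp},
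\[
w_{R,K}-p\le\Delta+\osc_J\big(\bar h_N(0,\cdot)-p\big)+1\qquad\text{on }[0,T]\times J .
\]
With $\mathbb Q$-probability at least $\frac12$ the oscillation is at most $C\sqrt R$, and this event is independent of $w_{R,K}$. Hence, by the Cauchy--Schwarz inequality,
\[
\Pro\big(\sup(w_{R,K}-p)>C\sqrt R+z\big)\le2\,\mathbb Q(\Delta>z)\le Ce^{C(K^2+1)R-cz^2}.
\]
So for a large enough $C_1$,
\[
\Pro\big(\sup(w_{R,K}-p)>C_1(K+1)\sqrt R+z\big)\le Ce^{-(K+1)R-cz^2}.
\]
We now drive all the barriers by the noise of $h_N$ and sum over $R$ and $K$. This yields a random variable $\Xi\ge0$, with $\Pro(\Xi>z)\le Ce^{-cz^2}$, such that for all $R$ and $K$
\[
w_{R,K}\le C_1(K+1)\sqrt R+\Xi\qquad\text{on }[0,T]\times[-R,R].
\]

\medskip
{\it Step 2. Iteration.} Let $S(R)$ be the supremum of the positive part of $h_N$ on $[0,T]\times[-R,R]$, and take $K=\lceil S(2R)/R\rceil$. On the parabolic boundary of $(0,T)\times(-2R,2R)$ we have $h_N\le w_{R,K}+3AR$. Lemma \ref{comp} gives
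\[
S(R)\le3AR+1+C_1\Big(\frac{S(2R)}R+2\Big)\sqrt R+\Xi .
\]
For $R\ge16C_1^2$ this implies
\[
\frac{S(R)}R\le\frac12\,\frac{S(2R)}{2R}+C+\Xi .
\]
The supremum of $S(R)/R$ over these $R$ is almost surely finite, since $h_N$ grows at most linearly. It is therefore at most $2(C+\Xi)$, and the estimate follows.
\end{proof}

\section{Scaling limit and linear response}

\begin{Theorem}\label{TEW}
Assume Hypothesis 1 and let $\rho,a\in\R$. Let $h_N$ solve \eqref{resc} in $\R$, with deterministic data such that $h_N^0\to h^0$ locally uniformly and $|h^0_N(y)|\le A(1+|y|)$. Let $h$ solve \eqref{lim} in $\R$ with datum $h^0$. Then $(h_N,\xi)$ converges in law to $(h,\xi)$, with locally uniform convergence on $[0,\infty)\times\R$ in the first component.
\end{Theorem}

\begin{proof}
Fix a compact rectangle $Q\subset[0,T]\times\R$ and $K\ge A$. For large $R$, let $h_N^\pm$ solve \eqref{resc} in $(-R,R)$ with data
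\[
h_N^0(y)\pm2K(1+R)(|y|-R+1)_+ .
\]
By Lemma \ref{comp}, we always have $h_N^-\le h_N^+$, and $h_N^-\le h_N\le h_N^+$ in $Q$ on the event $\{\Theta_N\le K\}$. By Proposition \ref{dir}, each of $h_N^\pm$ converges in law, jointly with $\xi$, to the corresponding solution of \eqref{lim}.

As $R\to\infty$, both of these linear solutions converge to $h$ on $Q$, and so do their means. Indeed the data and boundary values grow at most linearly in $R$, whereas the heat kernel has Gaussian decay.

Let $(h^-,h^+)$ be any joint limit point of $(h_N^-,h_N^+)$, for given $R$. Since $h^-\le h^+$, at each point of $Q$
\[
\E|h^+-h^-|=\E\,h^+-\E\,h^-\to0\qquad\text{as }R\to\infty .
\]
These pairs are tight in $C(Q)^2$ as $R\to\infty$, so $\sup_Q(h^+-h^-)\to0$ in probability. Hence, for each $\delta>0$,
\[
\limsup_{R\to\infty}\limsup_{N\to\infty}\Pro\big(\sup_Q|h_N-h_N^+|>\delta\big)\le\sup_N\Pro(\Theta_N>K).
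\]
By Proposition \ref{apr}, the right side tends to zero as $K\to\infty$.
\end{proof}

Theorem \ref{TEW} describes the effect of a force $F$ up to times of order $|F|^{-4/3}$. We now iterate it to reach infinite times.

\begin{Theorem}\label{TE}
Assume Hypothesis 1 and let $\rho\in\R$. Let $u^F$ solve \eqref{eq} in $\R$, with a datum such that $u_0(x)-\rho x$ is bounded. For every $\delta>0$ there is $F_0>0$ such that, if $0<|F|<F_0$, then almost surely
\[
\limsup_{t\to\infty}\Big|\frac{u^F(t,0)}{Ft}-\mu\Big|\le\delta .
\]
\end{Theorem}

\begin{proof}
By Lemma \ref{comp} we may assume $u_0(x)=\rho x$. Fix $a$ with the sign of $F$ and put $N=(a/F)^{2/3}$. Then $h_N$ solves \eqref{resc} with datum $0$, and $N\to\infty$ as $F\to0$.

\medskip
{\it Step 1. One unit of time.} Let $X_N$ be the maximum over $|y|\le1$, at time $1$, of the solution of \eqref{resc} in $\R$ with datum $|y|$. By Proposition \ref{apr}, the variables $e^{X_N}$ are uniformly integrable. In \eqref{lim} the force only adds $\mu at$ to the solution. So Theorem \ref{TEW} gives
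\begin{equation}\label{one}
\lim_{N\to\infty}\E\,e^{X_N}=C_0\,e^{\mu a},
\end{equation}
where $C_0<\infty$ does not depend on $a$.

\medskip
{\it Step 2. Iteration.} For integers $n\ge0$ and $j$, let $M_{n,j}=\max_{|y-j|\le1}h_N(n,y)$. Let $X_{n,j}$ be the maximum over $|y-j|\le1$, at time $n+1$, of the solution started at time $n$ from $|y-j|$. It is independent of the noise up to time $n$. A translation by $j$ preserves \eqref{resc} up to a vertical shift in $[0,N^{-1/2})$. So, by Lemma \ref{comp}, $X_{n,j}$ is at most $1$ plus a copy of $X_N$.

For every $y$ we have
\[
h_N(n,y)\le\sup_i\big(M_{n,i}-|i-j|\big)+1+|y-j| .
\]
Lemma \ref{comp} therefore gives
\begin{equation}\label{rec}
M_{n+1,j}\le\sup_i\big(M_{n,i}-|i-j|\big)+2+X_{n,j}.
\end{equation}
Put $m_n=\sup_j\E\,e^{M_{n,j}}$, so that $m_0=1$. We exponentiate \eqref{rec}, bound the supremum by a sum, and use independence:
\[
m_{n+1}\le e^3\Big(\sum_{i\in\Z}e^{-|i|}\Big)\,\E\,e^{X_N}\;m_n .
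\]
By \eqref{one}, there is $C_1$ independent of $a$ such that, once $N$ is large enough, $m_n\le e^{(\mu a+C_1)n}$ for all $n$.

\medskip
{\it Step 3. Conclusion.} Inequality \eqref{rec} also bounds the maximum of $h_N(t,0)$ over $t\in[n,n+1]$, if $X_{n,0}$ is replaced by the corresponding maximum over that time interval. The latter has a finite exponential moment by Proposition \ref{apr}. Markov's inequality and the Borel--Cantelli lemma give, almost surely,
\[
\limsup_{t\to\infty}h_N(t,0)/t\le\mu a+C_1 .
\]
The same argument with minima and the datum $-|y|$ gives the lower bound $\mu a-C_1$ for the lower limit, after enlarging $C_1$. Since $u^F(N^2t,0)/(FN^2t)=h_N(t,0)/(at)$, we obtain
\[
\limsup_{t\to\infty}\Big|\frac{u^F(t,0)}{Ft}-\mu\Big|\le\frac{C_1}{|a|}
\]
for all sufficiently small $|F|$. It remains to choose $|a|\ge C_1/\delta$.
\end{proof}

\begin{Remark}
If $V$ is not constant, Proposition \ref{bounds} shows that $\mu$ is a bounded, non-constant function of $\rho$. So the response to a small force depends nonlinearly on the slope, although \eqref{eq} contains no nonlinear term in $\partial_xu$. Such a dependence is the basis of the prediction in \cite{KS}.
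\end{Remark}

\begin{Theorem}\label{TA}
Let $\mu_\epsilon$ be the mobility at slope $0$ of the sine-Gordon equation of Example \ref{SG}. Then
\[
\lim_{\epsilon\to0}\epsilon\log\mu_\epsilon=-8 .
\]
\end{Theorem}

\begin{proof}
We work with the variable $\phi$, of period $2\pi$. This changes neither \eqref{mu} nor \eqref{kink}. Let
\[
\En(\phi)=\int_\R\big(\tfrac12(\phi')^2+1-\cos\phi\big)\,dx ,
\]
and let $\En_l$ be the same integral over $[-l,l]$. Call a path \emph{admissible} if it has finite energy and equals a multiple of $2\pi$ near each of $\pm\infty$.

\medskip
{\it Step 1. Large deviations.} Here $\theta=0$. Let $\psi_\epsilon$ be the ground state of $-\frac\epsilon2\partial_z^2+\epsilon^{-1}(1-\cos z)$, normalized in $L^2$ of the uniform probability on the circle, and let $\lambda_\epsilon$ be its eigenvalue. A trial function of width $\sqrt\epsilon$ gives $\lambda_\epsilon\le C$. Domination by the heat kernel at time one then gives $\psi_\epsilon\le C\epsilon^{-1/4}$.

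By \eqref{dens}, the law of $\phi|_{[-l,l]}$ has density
\[
\psi_\epsilon(\phi(-l))\,\psi_\epsilon(\phi(l))\,\exp\Big(2l\lambda_\epsilon-\frac1\epsilon\int_{-l}^l(1-\cos\phi)\,dx\Big)
\]
with respect to a Brownian motion of variance $\epsilon$ with uniform starting point. By Schilder's theorem, it satisfies the large deviation upper bound with rate $\En_l$.

A path with $\En_l\le M$ comes within $C\sqrt{M/l}$ of $2\pi\Z$ in both $[-l,-l/2]$ and $[l/2,l]$. So it agrees on $[-l/2,l/2]$ with an admissible path of energy at most $\En_l+CM/l$. We apply Varadhan's lemma and let $l\to\infty$. If a closed set $A$ and a continuous function $\Psi$ depend only on a bounded interval, and $\Psi$ grows at most linearly in the oscillation of the path there, we get
\begin{equation}\label{ld}
\limsup_{\epsilon\to0}\epsilon\log\nu(A)\le-\inf_A\En,\qquad\limsup_{\epsilon\to0}\epsilon\log\E\,e^{\Psi/\epsilon}\le\sup(\Psi-\En).
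\end{equation}
The infimum and supremum are taken over admissible paths.

\medskip
{\it Step 2. Upper bound.} Let $k$ be a smooth probability density with compact support, and put $\bar\phi=\int k\phi\,dx$. Let $S$ be smooth, with $S(z)-z$ of period $2\pi$ and $S'$ supported within distance $\delta$ of $\pi+2\pi\Z$. For $f=S(\bar\phi)-\bar\phi$ we have $1+\nabla f=\int k(z)\,S'(\bar\phi\circ\tau_{-z})\,dz$. Hence
\[
\mu_\epsilon\le\E\,S'(\bar\phi)^2\le C_\delta\,\nu\big(\operatorname{dist}(\bar\phi,\pi+2\pi\Z)\le\delta\big).
\]
An admissible path in this event takes a value within $\delta$ of $\pi+2\pi\Z$. Its energy is at least
\[
\int2|\phi'\sin(\phi/2)|\,dx\ge4\int_0^{\pi-\delta}\sin(z/2)\,dz=8-8\sin(\delta/2).
\]
By \eqref{ld}, letting $\delta\to0$, we get $\limsup\epsilon\log\mu_\epsilon\le-8$.

\medskip
{\it Step 3. Lower bound.} Let $H$ be smooth and nondecreasing from $0$ to $2\pi$, with $H'$ of compact support. By the Cameron--Martin formula and the periodicity of $\psi_\epsilon$,
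\[
\E\,\mathcal R_H^2=\E\,\mathcal R_H(\phi+H)=\E\,e^{\Psi_H/\epsilon},
\]
where
\[
\Psi_H(\phi)=\int\big(\tfrac12(H')^2-H''\phi+\cos\phi-\cos(\phi+H)\big)\,dx .
\]
By \eqref{kink} and \eqref{ld}, $\liminf\epsilon\log\mu_\epsilon\ge-\sup(\Psi_H-\En)$.

Let $H$ approach the kink $H_*(x)=4\arctan e^x$, with $H-H_*\to0$ in $L^1$ and $H'-H_*'\to0$ in $L^2$. Then $\Psi_H\le C(1+\sqrt\En)$, and $\Psi_H\to\Psi_{H_*}$ uniformly on sets of bounded energy. So it suffices to show that $\Psi_{H_*}-\En\le8$ on admissible paths.

Put $p=H_*'$ and $s=|\sin(\phi/2)|$. We have $0<p\le2$, $p'=\sin H_*$, $p^2/2=1-\cos H_*$ and $\int p^2dx=8$. Expanding the cosine and integrating by parts,
\[
8+\En-\Psi_{H_*}=\int\big(\tfrac12(\phi')^2+(2+p^2)s^2-2ps^2\phi'\big)\,dx .
\]
By the arithmetic-geometric mean inequality, the integrand is at least the left side of
\begin{equation}\label{elem}
s\big(|\phi'|\sqrt{4+2p^2}-2ps\,\phi'\big)\ge\phi's\Big(2-\frac{8s}\pi\Big).
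\end{equation}
We check \eqref{elem}. If $\phi'<0$, the left side is at least $2s|\phi'|$ and the right side is at most $(8/\pi-2)s|\phi'|$. If $\phi'\ge0$, we need $\sqrt{4+2p^2}-2ps\ge2-8s/\pi$. Both sides are affine in $s\in[0,1]$, and the case $s=0$ is clear. For $s=1$ the left side decreases in $p$, and at $p=2$ we have $\sqrt{12}-4>-0.54>2-8/\pi$.

Finally, for an admissible path the integral of the right side of \eqref{elem} is an integer multiple of
\[
\int_0^{2\pi}\Big(2\sin\frac z2-\frac8\pi\sin^2\frac z2\Big)dz=0 .
\]
Thus $\Psi_{H_*}-\En\le8$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} M. B\"uttiker, R. Landauer, \emph{Nucleation theory of overdamped soliton motion}, Phys. Rev. A 23 (1981).

\bibitem{CDF} S. Cerrai, G. Da Prato, F. Flandoli, \emph{Pathwise uniqueness for stochastic reaction-diffusion equations in Banach spaces with an H\"older drift component}, Stoch. PDE Anal. Comput. 1 (2013).

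\bibitem{C} J. M. C. Clark, \emph{The representation of functionals of Brownian motion by stochastic integrals}, Ann. Math. Statist. 41 (1970).

\bibitem{DZ} G. Da Prato, J. Zabczyk, \emph{Second Order Partial Differential Equations in Hilbert Spaces}, Cambridge University Press, 2002.

\bibitem{F} T. Funaki, \emph{Random motion of strings and related stochastic evolution equations}, Nagoya Math. J. 89 (1983).

\bibitem{GMP} N. Gantert, P. Mathieu, A. Piatnitski, \emph{Einstein relation for reversible diffusions in a random environment}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{GGM} A. Giunti, C. Gu, J.-C. Mourrat, \emph{Quantitative homogenization of interacting particle systems}, Ann. Probab. 50 (2022).

\bibitem{HS} M. Hairer, H. Shen, \emph{The dynamical sine-Gordon model}, Comm. Math. Phys. 341 (2016).

\bibitem{KV} C. Kipnis, S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. 104 (1986).

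\bibitem{KS} J. Krug, H. Spohn, \emph{Anomalous fluctuations in the driven and damped sine-Gordon chain}, Europhys. Lett. 8 (1989).

\bibitem{LR} J. L. Lebowitz, H. Rost, \emph{The Einstein relation for the displacement of a test particle in a random environment}, Stochastic Process. Appl. 54 (1994).

\bibitem{L} S. Lu, \emph{Equilibrium fluctuations of a one-dimensional nongradient Ginzburg--Landau model}, Ann. Probab. 22 (1994).

\bibitem{LZ} T. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988).

\bibitem{S} H. Spohn, \emph{Interface motion in models with stochastic dynamics}, J. Stat. Phys. 71 (1993).

\bibitem{V} S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Pitman Res. Notes Math. Ser. 283, Longman, 1993.

\bibitem{X} L. Xu, \emph{An invariance principle for stochastic heat equations with periodic coefficients}, arXiv:1505.03391.

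\end{thebibliography}

\end{document}
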